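\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbf R}}
\def\e{{\varepsilon}}
\def\d{{\partial}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\su{{\mathsf u}}
\def\moy#1{\langle #1\rangle}

\begin{document}
\title[Inhomogeneous oscillations and Whitham's equations]{Inhomogeneous oscillations in hyperbolic systems and the validity of Whitham's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{singular limits, modulation theory, life span, oscillations}
\maketitle

{\small{\bf Abstract.}
We study quasilinear hyperbolic systems with a source term of size $\e^{-1}$, which makes the solution oscillate at a frequency depending on the position or on the solution itself. For analytic data, neither small nor prepared, we show that the solution exists on a time interval independent of $\e$. It stays within $O(\e)$ of a periodic travelling wave whose parameters obey Whitham's modulation equations. This justifies Whitham's theory for the real nonlinear Klein--Gordon equation, in any dimension and without integrability. It also gives the strong field limit of a gas with pressure in a magnetic field of arbitrary geometry. In the class of systems considered, analyticity cannot be weakened to Gevrey regularity.}

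\vskip .4cm

{\small{\bf R\'esum\'e.}
Nous \'etudions des syst\`emes hyperboliques quasi lin\'eaires dont le terme source, de taille $\e^{-1}$, cr\'ee des oscillations de fr\'equence variable. Pour des donn\'ees analytiques g\'en\'erales, le temps de vie est minor\'e ind\'ependamment de $\e$, et la solution reste proche d'une onde p\'eriodique modul\'ee selon les \'equations de Whitham. Cela s'applique \`a l'\'equation de Klein--Gordon non lin\'eaire r\'eelle et \`a un gaz avec pression dans un champ magn\'etique intense.}

\section{Introduction}

This paper is concerned with hyperbolic systems whose solutions are forced to oscillate in time, at a high frequency which is not the same at all points.

When the penalization is skew-symmetric with constant coefficients, the oscillations do not affect the regularity in space. Energy estimates then provide a uniform life span, and the limit is found by filtering. We refer to \cite{KM,Sch} for the general theory, to \cite{CT} for a rotating gas and to \cite{Gr1} for plasma oscillations.

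When the frequency varies, neighbouring points drift out of phase, and the derivatives of the solution become of size $t/\e$. This is usually avoided by preparing the data so that the oscillations are small, as in \cite{Du}. Gallagher and Saint-Raymond \cite{GSR} were able to treat general data for a pressureless gas in an inhomogeneous magnetic field. They obtained a uniform life span and an order one correction of the phase. Their proof uses the fact that the velocity solves an ordinary differential equation along each trajectory, which is no longer true once the oscillators interact through a pressure or a Laplacian.

For interacting oscillators, the expected behaviour is given by the formal modulation theory of Whitham \cite{Wh} and Luke \cite{Lu}, whose basic example is the nonlinear Klein--Gordon equation. For conservative equations, that theory has been justified in two situations. The first is that of integrable equations \cite{LL}. In particular Buckingham and Miller \cite{BM} describe, for small times, reflectionless solutions of the one-dimensional sine-Gordon equation which approximate bell-shaped impulse data. The second is that of equations with a gauge symmetry, whose periodic waves are exponentials $ae^{i\theta}$; see \cite{Ge,Gr2,DS,BKZ}. For a real nonlinear wave equation, Lebeau \cite{Le} constructed the formal expansion with smooth data and proved it to be unstable. We know of no justification on a time interval independent of $\e$ for real, non-integrable Klein--Gordon equations.

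We give such a justification here for analytic data, in a general class of systems whose oscillations are inhomogeneous, as in \cite{GSR}.

\subsection{A class of penalized systems}

The unknown $U(t,x)\in\R^N$ satisfies
\begin{equation}\label{sys}
\d_tU+\sum_{j=1}^dA_j(U)\d_jU=\frac1\e F(U)+G(U),\qquad x\in\R^d,\ t>0.
\end{equation}
All functions of $U$ may also depend on a given vector of parameters $\beta=\beta(x)$, which we omit from the notation. A prime on such a function denotes the derivative in $U$, and $A(U;k)=\sum k_jA_j(U)$. A \emph{conservation law} is a pair $(\mu,\psi)$ of analytic functions such that $\mu'F=0$ and $\mu'A_j=\psi_j'$ for all $j$. Our assumptions hold on an open set $\cO$ of values of $(\beta,U)$.

\medskip\noindent
$(H0)$ The functions $A_j,F,G$ are real analytic. There is a smooth, symmetric, positive definite matrix $\Sigma(U)$ such that each $\Sigma A_j$ is symmetric.

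\medskip\noindent
$(H1)$ There are $N-1$ conservation laws, with densities $m=(m_1,\dots,m_{N-2})$ and $\eta$, and $m'$ has rank $N-2$. Thus $F$ is tangent to the surfaces on which $\beta$ and $m$ are constant, which we call leaves.

\medskip\noindent
$(H2)$ Each orbit of $F$ in $\cO$ is a closed curve or an equilibrium. On a closed curve, the restriction of $\eta$ to the leaf has no critical point. At an equilibrium it has a nondegenerate minimum, and the restriction of $F$ to the leaf has a nonzero linearization.

\medskip
In other words, each point carries one undamped oscillator, which may be anharmonic. Here are three examples.

\medskip\noindent
$\bullet$ \emph{The nonlinear Klein--Gordon equation}
\begin{equation}\label{KG}
\e^2(\d_t^2u-\Delta u)+V'(u)=0.
\end{equation}
We take $V$ analytic on an open interval $J\ni0$, with $V(0)=0$, $V''(0)>0$ and $uV'(u)>0$ for $u\ne0$. Let $E_*$ be the smaller of the limits of $V$ at the ends of $J$. For the sine-Gordon equation, $V=1-\cos u$, $J=\,]-\pi,\pi[$ and $E_*=2$. With $y=\e\d_tu$ and $z=\e\nabla u$ we obtain the symmetric system
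\begin{equation}\label{KG1}
\d_tu=\frac y\e,\qquad \d_ty-\nabla\cdot z=-\frac{V'(u)}\e,\qquad \d_tz-\nabla y=0,
\end{equation}
which preserves $z-\e\nabla u$. The assumptions hold on $\{\frac12y^2+V(u)<E_*\}$, with $m=z$ and $\eta=\frac12(y^2+|z|^2)+V(u)$.

\medskip\noindent
$\bullet$ \emph{A compressible gas in a strong magnetic field}, in $\R^3$:
\begin{equation}\label{gas}
\d_t\rho+\nabla\cdot(\rho u)=0,\qquad \d_tu+u\cdot\nabla u+\nabla h(\rho)=\frac1\e u\wedge B(x).
\end{equation}
The enthalpy $h$ is analytic, with $h'>0$. We take $\beta=B$, $\cO=\{B\neq0,\ \rho>0\}$, $\Sigma={\rm diag}(h',\rho,\rho,\rho)$, $m=(\rho,\rho u\cdot B)$ and $\eta=\frac12\rho|u|^2+\int^\rho h$. On each leaf, $F$ generates a rotation of frequency $|B|$. Planar flows with vertical $B$ include the shallow water equations with a variable Coriolis parameter.

\medskip\noindent
$\bullet$ \emph{A two-fluid plasma with Debye length $\e$}, on the line:
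\begin{gather*}
\d_t\rho_\pm+\d_x(\rho_\pm u_\pm)=0,\qquad
M_\pm(\d_tu_\pm+u_\pm\d_xu_\pm)+\d_xh_\pm(\rho_\pm)=\pm\mathcal E/\e,\\
\d_t\mathcal E=-(\rho_+u_+-\rho_-u_-)/\e.
\end{gather*}
This system propagates the Gauss law $\e\d_x\mathcal E=\rho_+-\rho_-+n(x)$, for any doping profile $n$. Here $m=(\rho_+,\rho_-,M_+u_++M_-u_-)$ and $\eta$ is the total energy. On each leaf we have a harmonic oscillator, of frequency $(\rho_+/M_++\rho_-/M_-)^{1/2}$.

\subsection{Formal analysis}

Let us first recall the argument of \cite{GSR} for the planar equation
$$\d_tu+u\cdot\nabla u+\e^{-1}b(x)u^\perp=0,\qquad u^\perp=(u_2,-u_1).$$
The phase is not taken from the linear problem. It is an unknown, namely the integral $\phi=\e^{-1}\int_0^tb(X)$ of the frequency along the trajectory $X$. This phase is never stationary, so that oscillating terms can be integrated by parts. One finds that $X-x$ is $O(\e)$, while the Jacobian of $X$ is $1+t\,u\cdot\nabla\log b+O(\e)$. The solution lives as long as this Jacobian is positive, although its gradient is large.

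This result can be read in a way which no longer refers to trajectories. Freeze $b$, and look for a solution depending only on $\theta=(\omega t+k\cdot x)/\e$. One finds $u=w\cos\phi-w^\perp\sin\phi$, with $b\,d\theta=(\omega+k\cdot u)\,d\phi$. The period in $\theta$ is $2\pi$ when $\omega=b$, and then
$$\theta=\phi+b^{-1}k\cdot(w\sin\phi+w^\perp\cos\phi)+{\rm const}.$$
For $k=t\nabla b$, this is an implicit equation of the type which defines the phase in \cite{GSR}, and the above Jacobian is $(\omega+k\cdot u)/\omega$. The solution is therefore, locally, an exact nonlinear plane wave, whose wave vector has been created by the variation of the frequency.

For System (\ref{sys}), the plane waves are the $2\pi$-periodic solutions of
\begin{equation}\label{wave}
\big(\omega+A(\cU;k)\big)\d_\theta\cU=F(\cU).
\end{equation}
We shall see that for small $k$ there is such a wave $\cU(k,w,\theta)$ starting from any state $w$, with a frequency $\omega=\Omega(k,w)>0$. Integration along the orbits of (\ref{wave}) will replace integration along the trajectories, and the invertibility of $\omega+A$ will replace that of the flow. The phase $S/\e$ is again an unknown, determined by $\d_tS=\Omega(\nabla S,w)$.

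One difficulty is absent from \cite{GSR}. As the oscillators interact, the wave may be unstable, and errors may grow like $e^{Ct/\e}$. No fixed number of integrations by parts is then sufficient. We need about $1/\e$ of them, with a correction of the phase at each step.

\subsection{Main results}

Let $\cA$ be the class of real functions on $\R^d$ which have a bounded holomorphic extension to some strip $|{\rm Im}\,x|<\delta$. It contains all periodic analytic functions. Brackets $\moy\cdot$ denote the mean in $\theta$.

\begin{Thm}\label{existence}
Assume $(H0)(H1)(H2)$. Let $\beta,U_0,U_1\in\cA$, and suppose that $(\beta,U_0)$ takes its values in a compact set $K\subset\cO$. There are $T^*,\e_0>0$ such that, for $0<\e\le\e_0$, System (\ref{sys}) has a unique classical solution $U_\e$ on $[0,T^*]\times\R^d$ with initial value $U_0+\e U_1$. For a given system, $T^*$ and $\e_0$ depend only on $K$, on the width of the strip and on the bounds of the data there.
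\end{Thm}

The analogous statement for Gevrey data is false, as Remark \ref{gevrey} shows. On the interval $[0,T^*]$ the solution is described as follows.

\begin{Thm}\label{asymptotics}
Under the assumptions of Theorem \ref{existence}, there are analytic functions $S,w,\sigma$ of $(t,x)$, independent of $\e$ and with initial values $0,U_0,0$, such that $\d_tS=\Omega(\nabla S,w)$ and
\begin{equation}\label{approx}
\Big\|U_\e-\cU\Big(\nabla S,w,\frac S\e+\sigma\Big)\Big\|_{L^\infty([0,T^*]\times\R^d)}\le C\e.
\end{equation}
The pair $(S,w)$ solves the closed system (\ref{modul}) below. For any smooth $f$, the function $f(U_\e)$ converges weakly to $\moy{f(\cU)}$, and each conservation law yields Whitham's equation
\begin{equation}\label{whitham}
\d_t\moy{\mu(\cU)}+\sum_j\d_j\moy{\psi_j(\cU)}=\moy{(\mu'G)(\cU)}+\sum_j\moy{\d_\beta\psi_j(\cU)}\,\d_j\beta.
\end{equation}
\end{Thm}

For (\ref{KG}), this gives the semiclassical limit for all data $u=u_0$, $\e\d_tu=u_1$ in $\cA$ with $\sup(\frac12u_1^2+V(u_0))<E_*$. One takes $U_0=(u_0,u_1,0)$ and $U_1=(0,0,\nabla u_0)$. The data are prescribed exactly, and the amplitude may vanish. For (\ref{gas}), the behaviour of the density and of the trajectories is given in Corollary \ref{corgas}.

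The method also applies to wave trains which oscillate in space from the start, with no restriction on the size of the wave vector. This is Whitham's original problem. The general result is Proposition \ref{exact}, and we state it here for (\ref{KG}). Let $\nu(E)$ be the frequency of the oscillator with potential $V$ at energy $E<E_*$. For $a=(a_1,a_2)$, set $E=V(a_1)+\frac12a_2^2$, and define the $2\pi$-periodic function $\su(a,\theta)$ by
$$\nu(E)^2\su_{\theta\theta}+V'(\su)=0,\qquad (\su,\nu\su_\theta)|_{\theta=0}=a.$$
With $W(E)=\moy{\su_\theta^2}$ and $\omega(k,E)=(|k|^2+\nu(E)^2)^{1/2}$, Whitham's equations are
\begin{equation}\label{whKG}
\d_tS=\omega(\nabla S,E),\qquad \d_t\big(W(E)\d_tS\big)=\nabla\cdot\big(W(E)\nabla S\big).
\end{equation}

\begin{Thm}\label{trains}
Let $\nabla S_0$ and $\alpha_0:\R^d\to J$ belong to $\cA$, and set $E_0=V(\alpha_0)$. Suppose that $\sup E_0<E_*$ and that $|\d_E(\omega W)|(\nabla S_0,E_0)$ has a positive lower bound. Then there are $T^*>0$ and analytic functions $S,a,\sigma$, with initial values $S_0,(\alpha_0,0),0$, such that $(S,E(a))$ solves (\ref{whKG}) and the following holds. For all small $\e$, Equation (\ref{KG}) has a solution $u_\e$ with
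$$\Big\|u_\e-\su\Big(a,\frac S\e+\sigma\Big)\Big\|_{L^\infty([0,T^*]\times\R^d)}\le C\e.$$
\end{Thm}

The assumption on $\d_E(\omega W)$ only says that (\ref{whKG}) can be solved for $\d_tE$. No hyperbolicity of (\ref{whKG}) and no stability of the waves is required. Since the action $\nu W$ has derivative $1/\nu$, one has $\omega\,\d_E(\omega W)=1+|k|^2W'(E)$. The assumption is therefore automatic when $\nu$ is nonincreasing, as it is for the sine-Gordon equation.

All these results are local in the slow time $t$. We do not claim that they hold on the whole life span of the modulation equations, and we do not decide whether (\ref{gas}) has a uniform life span for Sobolev data.

\medskip
Besides the non-stationary phase lemma of \cite{GSR}, used in Section 4, the proofs borrow several known ideas. The expansion with an unknown phase is that of \cite{Lu,Le}, and goes back to \cite{Kr} for ordinary differential equations. Exponentially accurate averaging is due to Neishtadt \cite{Ne}. The use of an exponentially small residual to offset a crude energy estimate is due to G\'erard \cite{Ge}, for the Schr\"odinger equation. Our norms combine analytic symbols \cite{Sj} with the majorant series of Lax \cite{La}.

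In Section 2 we construct the periodic waves, and rewrite (\ref{sys}) with the phase as an independent variable. Section 3 solves the resulting equation to all orders by a single fixed point, and deduces Theorem \ref{existence}. Theorems \ref{asymptotics} and \ref{trains} are proved in Section 4.

\section{Formulation of the system in terms of the phase}

We first show that the orbits of $F$ remain closed when a small wave vector is introduced (Paragraph \ref{secwaves}). We then derive the equations for the corrections to these waves (Paragraph \ref{secprofile}).

\subsection{Periodic waves associated with the source}\label{secwaves}

For small $\kappa\in\R^d$, consider the vector field $F_\kappa=(I+A(\cdot\,;\kappa))^{-1}F$.

\begin{Lem}\label{period}
Assume $(H0)(H1)(H2)$. In a neighbourhood of $\cO\times\{\kappa=0\}$ there is an analytic function $\tau(\kappa,U)>0$ such that $\exp(\tau F_\kappa)U=U$. Away from the equilibria, $\tau$ is the minimal period.
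\end{Lem}

{\bf Proof of Lemma \ref{period}.}
Each conservation law gives a first integral $\mu_\kappa=\mu+\kappa\cdot\psi$ of $F_\kappa$, because
$$\mu_\kappa'F_\kappa=\mu'\big(I+A(\cdot\,;\kappa)\big)F_\kappa=\mu'F=0.$$
Consider a closed orbit of $F$ and a small transverse hypersurface. By $(H1)$ and $(H2)$, the functions $(m_\kappa,\eta_\kappa)$ are coordinates on that hypersurface for small $\kappa$. The first return map of $F_\kappa$ preserves them, so it is the identity. The return time is analytic by the implicit function theorem.

Near an equilibrium, the analytic Morse lemma with parameters gives coordinates $(m_\kappa,\xi)$, with $\xi\in\R^2$, in which $\eta_\kappa-|\xi|^2$ does not depend on $\xi$. In these coordinates $F_\kappa$ has only a $\xi$-component, which is orthogonal to $\xi$. This component is therefore $\lambda\xi^\perp$ with $\lambda$ analytic, and $\lambda\ne0$ by $(H2)$. The orbits are circles, and their period
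$$\tau=\int_0^{2\pi}|\lambda(\kappa,m_\kappa,\xi\cos\phi+\xi^\perp\sin\phi)|^{-1}\,d\phi$$
is analytic, including at $\xi=0$.

These local definitions agree away from the equilibria, hence everywhere by continuity. \qed

\medskip
We now isolate the properties of a family of waves which will be needed. Let $\Omega(k,w)$ and $\cU(k,w,\theta)$ be analytic for $(\beta,k,w)$ in an open set $\cD$, with $w\in\R^N$. Suppose that $\cU$ takes its values in $\cO$, is $2\pi$-periodic and solves (\ref{wave}) with $\omega=\Omega$, the matrix $\Omega+A(\cU;k)$ being invertible. For fixed $(\beta,k,w)$, set
$$P(U)=\big(\Omega(k,w)+A(U;k)\big)^{-1},\qquad R(U)=P(U)F(U),$$
so that $\d_\theta\cU=R(\cU)$. Define two matrices by
\begin{equation}\label{defM}
\d_\theta Y=R'(\cU)Y,\quad Y|_{\theta=0}=I,\qquad \cM=\int_0^{2\pi}Y^{-1}P(\cU)\,\d_w\cU\,d\theta.
\end{equation}
The family is called \emph{admissible} if $\cM$ is invertible on $\cD$. Its modulation system is
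\begin{equation}\label{modul}
\begin{gathered}
\d_tS=\Omega(\nabla S,w),\\
\int_0^{2\pi}Y^{-1}P(\cU)\Big(\d_t\cU+\sum_jA_j(\cU)\d_j\cU-G(\cU)\Big)d\theta=0,
\end{gathered}
\end{equation}
where $\cU=\cU(\nabla S,w,\theta)$ is differentiated at fixed $\theta$. The coefficient of $\d_tw$ in the second equation is $\cM$.

\begin{Lem}\label{family}
Assume $(H0)(H1)(H2)$, and let $K\subset\cO$ be compact. There is an admissible family, defined near $\{(\beta,w)\in K,\ k=0\}$, such that $\Omega>0$ and $\cU(k,w,0)=w$.
\end{Lem}

{\bf Proof of Lemma \ref{family}.}
The equation $\Omega\,\tau(k/\Omega,w)=2\pi$ has an analytic solution close to $2\pi/\tau(0,w)$, by the implicit function theorem. We set
$$\cU(k,w,\theta)=\exp\Big(\frac\theta\Omega F_{k/\Omega}\Big)w.$$
It remains to compute $\cM$ at $k=0$. There $P=\Omega^{-1}I$, and $Y$ is the differential of the flow of $F$ at time $\theta/\Omega$. In particular $F(\cU)=YF(w)$. Writing $Q=\Omega^{-2}F(w)\,\d_w\Omega$, a column times a row, we find
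$$\d_w\cU=Y(I-\theta Q),\qquad \cM=\frac{2\pi}\Omega(I-\pi Q).$$
The period is constant along each orbit, so $\d_w\Omega\,F(w)=0$ and $Q^2=0$. Hence $\cM$ is invertible for $k=0$, and therefore for small $k$. \qed

\subsection{The equation on the profile}\label{secprofile}

Fix an admissible family. Given a phase $S(t,x)$, introduce the commuting operators
$$D_t=(\d_tS)\d_\theta+\e\d_t,\qquad D_j=(\d_jS)\d_\theta+\e\d_j.$$
The function $U(t,x,S/\e)$ solves (\ref{sys}) as soon as the profile $U(t,x,\theta)$ satisfies
\begin{equation}\label{profile}
D_tU+\sum_jA_j(U)D_jU-F(U)-\e G(U)=0.
\end{equation}
We look for a solution of the form
\begin{equation}\label{ansatz}
U=\cU(k,w,\theta)+\e v,\qquad S=S_0+\int_0^t\omega,\qquad \omega=\Omega(k,w),
\end{equation}
where $k,w$ and $v$ all depend on $\e$. The unknown is the triple $\Xi=(v,p,q)$, with $p$ and $q$ independent of $\theta$, and
\begin{equation}\label{wk}
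w=w_0+\e(w_1+\cL v)+\int_0^tp,\qquad k=\nabla S_0+\int_0^tq.
\end{equation}
Here $S_0,w_0,w_1$ are given functions of $x$. The linear operator $\cL$ has values independent of $t$ and $\theta$. It is zero except in Paragraph \ref{secKG}, where it serves to impose a constraint on the data.

We have $k=\nabla S$ provided that $q=\nabla\omega$. In that case, multiplying (\ref{profile}) by $\e^{-1}P(U)$ turns it into
\begin{equation}\label{eqv}
\d_\theta v=R'(\cU)v-P(\cU)\,\d_w\cU\,p+g,
\end{equation}
where
\begin{equation}\label{defg}
\begin{aligned}
g={}&\Big(\int_0^1\big(R'(\cU+s\e v)-R'(\cU)\big)ds\Big)v-\big(P(U)-P(\cU)\big)\d_w\cU\,p\\
&-P(U)\Big(\d_k\cU\,\nabla\omega+\e\d_tv+\sum_jA_j(U)\d_jU-G(U)\Big).
\end{aligned}
\end{equation}
We require $v=0$ at $\theta=0$ and at $\theta=2\pi$. The first condition will allow us to prescribe the data exactly, and the second determines $p=\d_tw$. By Duhamel's formula, it is enough to find a fixed point of the map $\Xi\mapsto\Xi^\sharp$ given by
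\begin{equation}\label{map}
\begin{gathered}
q^\sharp=\nabla\omega,\qquad p^\sharp=\cM^{-1}\int_0^{2\pi}Y^{-1}g\,d\theta,\\
v^\sharp(\theta)=Y(\theta)\int_0^\theta Y^{-1}\big(g-P(\cU)\,\d_w\cU\,p^\sharp\big)\,d\theta'.
\end{gathered}
\end{equation}
The last formula integrates the oscillating part of $g$ with respect to the phase, and its contribution to $U$ carries a factor $\e$. It plays the role of one integration by parts.

\section{Study of the profiles}

The map (\ref{map}) loses derivatives, but each derivative comes with a factor $\e$ or with an integration in time. In Paragraph \ref{secspaces} we define spaces of formal series in which both compensations are effective. We solve (\ref{map}) in Paragraph \ref{secbounds}, sum the series in Paragraph \ref{secsum}, and return to exact solutions in Paragraph \ref{secexist}.

\subsection{Spaces of formal series}\label{secspaces}

Let $0<r\le1/4$ and $0<T\le1$, and set $c_i=i!\,r^{-i}(i+1)^{-2}$. This sequence is nondecreasing. Consider formal series
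$$f=\sum_{n\ge0}\e^nf^{(n)}(t,x)=\sum_{n,j\ge0}\e^n\frac{t^j}{j!}f_{n,j}(x)$$
with real smooth coefficients. For $\ell=0,1,2$, let $\|f\|_\ell$ be the least constant such that
$$|\d_x^\alpha f_{n,j}(x)|\le\|f\|_\ell\,\frac{T^{-2n-j}}{(n+1)^2}\,c_{n+j+|\alpha|+\ell}\qquad\hbox{for all }n,j,\alpha,x.$$
This defines Banach spaces $\cB_0\subset\cB_1\subset\cB_2$. We use the same notation for vectors and matrices.

\begin{Lem}\label{algebra}
For scalar series and $\ell=0,1$, one has $\|fg\|_\ell\le49\|f\|_0\|g\|_\ell$ and
\begin{align*}
\|\d_jf\|_{\ell+1}&\le\|f\|_\ell,& \|\d_tf\|_{\ell+1}&\le T^{-1}\|f\|_\ell,\\
\|\e f\|_\ell&\le4T^2\|f\|_{\ell+1},& \Big\|\int_0^tf\Big\|_\ell&\le T\|f\|_{\ell+1}.
\end{align*}
\end{Lem}

{\bf Proof of Lemma \ref{algebra}.}
The four linear estimates follow from the definition by shifting one index. For the product, note that
\begin{equation}\label{seven}
\sum_{i=0}^M\frac{(M+1)^2}{(i+1)^2(M-i+1)^2}\le\sum_{i=0}^M\Big(\frac1{i+1}+\frac1{M-i+1}\Big)^2\le7,
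\end{equation}
so that $\sum_i\binom Mic_ic_{M-i}\le7c_M$. Apply to $f^{(n)}g^{(n')}$ a derivative in $(t,x)$ of total order $L$, and evaluate at $t=0$. By the Leibniz and Vandermonde formulas, the factors $c_i$ contribute
$$\sum_{i=0}^L\binom Lic_{n+i}\,c_{n'+\ell+L-i}\le\sum_{i=0}^L\binom M{n+i}c_{n+i}\,c_{M-n-i}\le7c_M,$$
where $M=n+n'+\ell+L$. The powers of $T$ are multiplicative. The sum over $n$, with $n+n'$ fixed, costs a second factor $7$ by (\ref{seven}). \qed

\begin{Lem}\label{subst}
Let $f_0\in\cA$ take its values in a compact set $K$, and let $H$ be real analytic near $K\times[0,2\pi]$. If $r$ is small enough, there is $\delta>0$ such that the series
$$H(f_0+f,\theta)=\sum_\gamma\frac1{\gamma!}\,\d^\gamma H(f_0,\theta)\,f^\gamma$$
converges in $\cB_0$ for $\|f\|_0\le\delta$. Its sum is a smooth, bounded and Lipschitz function of $(f,\theta)$. The numbers $r,\delta$ and the bounds do not depend on $T$.
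\end{Lem}

{\bf Proof of Lemma \ref{subst}.}
The function $H$ has a bounded holomorphic extension near $K\times[0,2\pi]$. On a narrow enough strip, the values of $f_0$ are as close to $K$ as we wish. By Cauchy's estimates, $|\d^\gamma H(f_0,\theta)|/\gamma!\le C^{|\gamma|+1}$ on that strip, for complex $\theta$ near $[0,2\pi]$.

A holomorphic function of $x$ which is bounded by $M$ on $\{\max_j|{\rm Im}\,x_j|<4r\}$ has norm at most $M$ in $\cB_0$, since $(i+1)^2\le4^i$. The result now follows from the product estimate. \qed

\subsection{Bounds on the profiles}\label{secbounds}

In the rest of this section we assume $(H0)$ and fix an admissible family. We suppose that $\beta,\nabla S_0,w_0,w_1\in\cA$, and that $(\beta,\nabla S_0,w_0)$ takes its values in a compact subset of $\cD$. We also suppose that $\cL$ is bounded from $C([0,2\pi];\cB_1)$ to $\cB_1$, uniformly in $T$.

\begin{Prop}\label{formal}
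For suitable $r$ and $T$, Equation (\ref{profile}) has a formal solution of the form (\ref{ansatz})--(\ref{wk}), with $k=\nabla S$ and $v|_{\theta=0}=0$. The series $S-S_0$ belongs to $\cB_0$, and $U$ is a smooth $2\pi$-periodic function of $\theta$ with values in $\cB_0$. The leading terms $(S^{(0)},w^{(0)})$ solve (\ref{modul}).
\end{Prop}

{\bf Proof of Proposition \ref{formal}.}
We work in the closed ball of radius $\Lambda$ of the space
$$C([0,2\pi];\cB_1)\times\cB_1\times\cB_1.$$
By Lemma \ref{algebra}, the increment
$$f=\big(k-\nabla S_0,\ w-w_0,\ \e v(\theta)\big)\in\cB_0$$
is an affine function of $\Xi$. Its linear part and its value at $\Xi=0$ both have norm at most $CT$.

Now $\omega$, $U$, $G(U)$ and all the matrices in (\ref{defg}) and (\ref{map}) are analytic functions of $(\beta,k,w,\e v,\theta)$. There are finitely many of them, and we fix $r$ so that Lemma \ref{subst} applies to all. If $T$ is small enough, depending on $\Lambda$, they are bounded by $C$ in $\cB_0$ and are $CT$-Lipschitz functions of $\Xi$. Here $C$ is independent of $T$ and $\Lambda$. We deduce three facts.

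\smallskip\noindent
$\bullet$ The terms $\nabla\omega$ and $\d_jU$ are bounded by $C$ and are $CT$-Lipschitz, with values in $\cB_1$.

\smallskip\noindent
$\bullet$ The matrices which multiply $v$ and $p$ in the first line of (\ref{defg}) vanish when $v=0$. Their norm in $\cB_0$ is therefore at most $CT\Lambda$.

\smallskip\noindent
$\bullet$ One has $\|\e\d_tv\|_1\le4T^2\|\d_tv\|_2\le4T\|v\|_1$.

\smallskip
Each term of (\ref{defg}) and (\ref{map}) contains at most one factor in $\cB_1$, the others being in $\cB_0$. By the product estimate, the map $\Xi\mapsto\Xi^\sharp$ thus has Lipschitz constant at most $C(\Lambda)T$. Its value at $0$ is bounded by a constant $C_0$ independent of $T$. We take $\Lambda=2C_0$, and then $T$ so small that $C(\Lambda)T\le1/2$. The map is then a contraction of the ball.

Its fixed point satisfies $q=\nabla\omega$, Equation (\ref{eqv}) and $v(0)=v(2\pi)=0$. Once $k,w,p$ are known, (\ref{eqv}) is an ordinary differential equation for $v$ in $\cB_1$, whose right-hand side is smooth and $2\pi$-periodic in $\theta$. Hence $v$ extends to a smooth periodic function. Finally, the term of order zero in $\e$ of the identity $\cM p=\int_0^{2\pi}Y^{-1}g$ is the second equation of (\ref{modul}). \qed

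\subsection{Summation of the series}\label{secsum}

From now on $r$ and $T$ are fixed, as well as an integer $s>d/2+1$. Let $f\in\cB_0$. Since $\sum_j\binom{M+j}j2^{-j}=2^{M+1}$, each $f^{(n)}$ is an analytic function for $|t|\le rT/2$, and
$$|\d_t^i\d_x^\alpha f^{(n)}|\le2\|f\|_0\,T^{-2n-i}\,(2/r)^M\,M!,\qquad M=n+i+|\alpha|.$$
Evaluation at a point, modulo a power of $\e$, is thus a continuous homomorphism on $\cB_0$. It follows that the substitution of Lemma \ref{subst} agrees at each point with the usual Taylor expansion in $\e$.

We also obtain that $U^{(n)}$ and $(S-S_0)^{(n)}$, together with their derivatives in $(t,x,\theta)$ up to order $s+2$, are bounded by
\begin{equation}\label{factorial}
C^{n+1}n!.
\end{equation}
For an integer $n_*$ we set
$$U_*=\sum_{n\le n_*}\e^nU^{(n)},\qquad S_*=\sum_{n\le n_*}\e^nS^{(n)},\qquad U^{\rm app}(t,x)=U_*\Big(t,x,\frac{S_*(t,x)}\e\Big).$$

\begin{Lem}\label{residual}
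There is $c>0$ such that the following holds for $n_*=\lfloor c/\e\rfloor$ and small $\e$. The left-hand side of (\ref{profile}), evaluated on $(U_*,S_*)$, is $O(e^{-c/\e})$ on $[0,rT/2]\times\R^d\times\R$, together with its derivatives up to order $s$. Moreover
\begin{equation}\label{leading}
U_*=U^{(0)}+O(\e),\qquad S_*=S^{(0)}+\e S^{(1)}+O(\e^2),
\end{equation}
with derivatives up to order $s+2$.
\end{Lem}

{\bf Proof of Lemma \ref{residual}.}
Keep $n_*$ fixed, and replace $\e$ by a complex number $\zeta$ with $|\zeta|\le\delta/n_*$, where $C\delta\le1/2$. We have $n!\le n_*^{n-1}$ for $1\le n\le n_*$, and $n!\le2n_*^{n-2}$ for $2\le n\le n_*$. Hence (\ref{factorial}) gives (\ref{leading}) with $\zeta$ in place of $\e$, uniformly in $n_*$.

For large $n_*$, the values of $U_*$ therefore lie in a fixed set where the coefficients of the system are holomorphic and bounded. The left-hand side of (\ref{profile}) and its derivatives up to order $s$ are then holomorphic and uniformly bounded on the disc $|\zeta|\le\delta/n_*$. By Proposition \ref{formal} they vanish to order $n_*+1$ at $\zeta=0$. By the Schwarz lemma they are bounded by $C(n_*|\zeta|/\delta)^{n_*+1}$. It remains to take $c=\delta/e$ and $\zeta=\e$. \qed

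\subsection{A uniform life span}\label{secexist}

\begin{Prop}\label{exact}
Under the assumptions of Paragraph \ref{secbounds}, consider smooth data $U^{\rm in}_\e$ such that
$$\big|(\e\d_x)^\alpha\big(U_\e^{\rm in}-U^{\rm app}|_{t=0}\big)\big|\le Ce^{-c/\e}\qquad\hbox{for }|\alpha|\le s.$$
There is $T^*>0$ such that, for small $\e$, the corresponding solution $U_\e$ of (\ref{sys}) exists on $[0,T^*]$. It satisfies (\ref{approx}), with $S^{(0)},w^{(0)},S^{(1)}$ in place of $S,w,\sigma$.
\end{Prop}

{\bf Proof of Proposition \ref{exact}.}
We pass to the variables $(t',x')=(t,x)/\e$, and denote by $\|\cdot\|$ the norm of $H^s_{ul}$, that is, the supremum of the $H^s$ norms over unit balls. We use the local theory of symmetrizable systems \cite{Ka}. For data in $H^s_{ul}$ with values in a compact subset of $\cO$, there is a unique local classical solution. It continues as long as its norm stays bounded and its values stay in a compact subset of $\cO$.

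In the new variables, $\beta$ and $U^{\rm app}$ have bounded derivatives up to order $s+1$, and their values lie in a fixed compact subset of $\cO$. The difference $Z=U_\e-U^{\rm app}$ satisfies
\begin{align*}
\d_{t'}Z+\sum_jA_j(U_\e)\d_{x_j'}Z={}&(F+\e G)(U_\e)-(F+\e G)(U^{\rm app})\\
&-\sum_j\big(A_j(U_\e)-A_j(U^{\rm app})\big)\d_{x_j'}U^{\rm app}-\mathcal R,
\end{align*}
where $\|\mathcal R\|\le Ce^{-c/\e}$ by Lemma \ref{residual}.

Suppose that $\|Z\|\le\delta_0$, where $\delta_0$ is small and fixed. By the product and composition estimates on unit balls, the right-hand side has norm at most $C(\|Z\|+e^{-c/\e})$. For $|\alpha|\le s$, the commutators $[\d^\alpha,A_j(U_\e)]\d_{x'_j}Z$ are $O(\|Z\|)$ in $L^2_{ul}$. The first derivatives of $\Sigma(U_\e)$ and $\Sigma A_j(U_\e)$ in $(t',x')$ are bounded. We differentiate in time the energies
$$\sum_{|\alpha|\le s}\int\Sigma(U_\e)\d^\alpha Z\cdot\d^\alpha Z\;e^{-\sqrt{1+|x'-x_0|^2}}\,dx',$$
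whose supremum over $x_0$ is equivalent to $\|Z\|^2$. After an integration by parts this gives
$$\|Z(t')\|^2\le Ce^{-2c/\e}+C\int_0^{t'}\big(\|Z\|^2+e^{-2c/\e}\big).$$
Hence $\|Z(t')\|\le Ce^{Lt'-c/\e}$, with $C$ and $L$ independent of $\e$.

Take $T^*=\min(rT/2,\,c/(2L))$. For $t'\le T^*/\e$ we get $\|Z\|\le Ce^{-c/(2\e)}$, which is less than $\delta_0/2$ for small $\e$. The solution therefore exists up to time $T^*$, and (\ref{approx}) follows from (\ref{leading}). \qed

\medskip
{\bf Proof of Theorem \ref{existence}.}
We use the family of Lemma \ref{family}, with $S_0=0$, $w_0=U_0$, $w_1=U_1$ and $\cL=0$. All the coefficients of $S$ vanish at $t=0$. Moreover $\cU=w$ and $v=0$ at $\theta=0$, so the series $U$ reduces to $U_0+\e U_1$ at $t=\theta=0$. Thus $U^{\rm app}|_{t=0}=U_0+\e U_1$ exactly, and Proposition \ref{exact} applies. The data have entered the estimates only through $K$ and their bounds on a strip. \qed

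\begin{Rem}\label{gevrey}
{\rm
Theorem \ref{existence} fails in every Gevrey class of index greater than one, because of parametric resonance, as in \cite{CDS}. For $d=1$ and $\xi\in\R^2$ with $|\xi|<1$, consider
$$\d_t\xi=\frac{\xi^\perp}\e,\qquad \d_tm_1=\d_xm_2,\qquad \d_tm_2=\d_x\big((1+\xi_1)m_1\big),\qquad \d_tm_3=m_1^2+m_3^2.$$
The matrix $A_1$ has rank two and the simple eigenvalues $\pm\sqrt{1+\xi_1}$. It is thus diagonalizable with constant multiplicities, which gives $(H0)$. Assumptions $(H1)$ and $(H2)$ hold with $\eta=|\xi|^2$.

Take $\xi=(\delta,0)$ at $t=0$, with $\delta>0$ small. The Mathieu equation $\phi''+\frac14(1+\delta\cos t')\phi=0$ lies in its first instability zone. It has a nonzero real solution with $\phi(t'+2\pi)=-e^{2\pi\lambda}\phi(t')$ and $\lambda>0$. Set $\gamma_\e=\exp(-1/(\e|\log\e|))$ and
$$m_1=\gamma_\e\,\phi\Big(\frac t\e\Big)\cos\frac x{2\e},\qquad m_2=2\gamma_\e\,\phi'\Big(\frac t\e\Big)\sin\frac x{2\e},\qquad m_3|_{t=0}=0.$$
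This defines a solution whose data converge to a constant in each of the above Gevrey classes. At $x=0$ and $t_\e=2/(\lambda|\log\e|)$ we have $m_3\ge c\,\e\gamma_\e^{-2}$, which tends to infinity. Since $\d_tm_3\ge m_3^2$, the life span tends to zero.
}
\end{Rem}

\section{Study of the limit equations}

It remains to identify the averaged equations. Paragraph \ref{secaverage} proves Theorem \ref{asymptotics}, Paragraph \ref{secgas} applies it to the gas, and Paragraph \ref{secKG} proves Theorem \ref{trains}.

\subsection{The averaged conservation laws}\label{secaverage}

In this paragraph and the next we are in the setting of Theorem \ref{existence}. We write $S,w,\sigma$ for $S^{(0)},w^{(0)},S^{(1)}$, and set $k=\nabla S$, $\omega=\d_tS$ and $\Theta=S/\e+\sigma$. The following is the non-stationary phase lemma of \cite{GSR}, in the form we need.

\begin{Lem}\label{nonstat}
Let $H(t,x,\theta)$ and the vector field $\mathsf v(t,x,\theta)$ be $2\pi$-periodic in $\theta$ and bounded in $C^1$. Suppose that $\omega+k\cdot\mathsf v$ has a positive lower bound, and that $\moy{H/(\omega+k\cdot\mathsf v)}=0$. If a curve satisfies $\dot X=\mathsf v(t,X,\Theta(t,X))+O(\e)$, then
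$$\int_0^tH\big(t_1,X(t_1),\Theta(t_1,X(t_1))\big)\,dt_1=O(\e)\qquad\hbox{for }t\le T^*.$$
\end{Lem}

{\bf Proof of Lemma \ref{nonstat}.}
The function $\chi=\int_0^\theta H/(\omega+k\cdot\mathsf v)$ is periodic in $\theta$ and bounded in $C^1$. Along the curve we have $\e\,d\Theta/dt=\omega+k\cdot\mathsf v+O(\e)$. The derivative of $\e\chi(t,X,\Theta)$ is therefore $H+O(\e)$. \qed

\medskip
{\bf Proof of Theorem \ref{asymptotics}.}
Propositions \ref{formal} and \ref{exact} give (\ref{modul}) and (\ref{approx}). We apply Lemma \ref{nonstat} with $\mathsf v=0$, $X$ constant and $H=f(\cU)-\moy{f(\cU)}$. Together with (\ref{approx}), this shows that the time primitive of $f(U_\e)-\moy{f(\cU)}$ is $O(\e)$, which proves the weak convergence. For a conservation law, the exact solution satisfies
$$\d_t\mu(U_\e)+\sum_j\d_j\big(\psi_j(U_\e)\big)=(\mu'G)(U_\e)+\sum_j\d_\beta\psi_j(U_\e)\,\d_j\beta.$$
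The weak limit of this identity is (\ref{whitham}). \qed

\subsection{Density and trajectories of the gas}\label{secgas}

For System (\ref{gas}), denote by $(\varrho,\mathsf v)(t,x,\theta)$ the wave $\cU(k,w,\theta)$, and set $\bar u=\moy{\varrho\mathsf v}/\moy\varrho$. Since $\Omega(0,w)=|B|$, we have $k=t\nabla|B|+O(t^2)$. Reducing $T^*$ if necessary, we may assume that $\omega+k\cdot\mathsf v$ has a positive lower bound.

\begin{Cor}\label{corgas}
Let $B,\rho_0,u_0\in\cA$, with $|B|$ and $\rho_0$ bounded below by positive constants. For small $\e$, the solution of (\ref{gas}) exists on $[0,T^*]$, and
$$u_\e=\mathsf v(t,x,\Theta)+O(\e),\qquad \rho_\e=\moy\varrho\,\frac{\omega+k\cdot\bar u}{\omega+k\cdot u_\e}+O(\e).$$
The field $\bar u$ is parallel to $B$. Each trajectory of $u_\e$ stays within $O(\e)$ of the trajectory of $\bar u$ issued from the same point, hence of a field line.
\end{Cor}

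{\bf Proof of Corollary \ref{corgas}.}
Let $\Pi$ be the pressure, so that $\Pi'=\rho h'$. Equation (\ref{wave}) reads
$$\d_\theta\big(\varrho(\omega+k\cdot\mathsf v)\big)=0,\qquad \d_\theta\big(\varrho(\omega+k\cdot\mathsf v)\mathsf v+\Pi(\varrho)k\big)=\varrho\mathsf v\wedge B.$$
The first identity gives $\varrho(\omega+k\cdot\mathsf v)=\moy\varrho(\omega+k\cdot\bar u)$, and the formula for $\rho_\e$ follows from (\ref{approx}). The mean of the second gives $\bar u\wedge B=0$.

As $(\omega+k\cdot\mathsf v)^{-1}$ is proportional to $\varrho$, Lemma \ref{nonstat} applies to $H=\mathsf v-\bar u$ along any trajectory $X$ of $u_\e$. Thus
$$X(t)=X(0)+\int_0^t\bar u(t_1,X(t_1))\,dt_1+O(\e),$$
and Gronwall's lemma concludes the proof. \qed

\subsection{Wave trains of the Klein--Gordon equation}\label{secKG}

We finally prove Theorem \ref{trains}. For System (\ref{KG1}) we use the parameters $w=(a,\bar z)\in\R^2\times\R^d$ and the family
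$$\Omega=\omega(k,E(a)),\qquad \cU=\big(\su,\ \omega\su_\theta,\ k\su_\theta+\bar z\big).$$
It solves (\ref{wave}), and it is analytic by Lemma \ref{period} with $\kappa=0$. The eigenvalues of $\omega+A(k)$ are $\omega$ and $\omega\pm|k|$, which are positive.

\begin{Lem}\label{KGadm}
If $a=(\alpha,0)$ and $\d_E(\omega W)\ne0$, then $\cM$ is invertible.
\end{Lem}

{\bf Proof of Lemma \ref{KGadm}.}
Let $\cM\dot w=0$, and denote by a dot the derivative in the direction $\dot w$, at fixed $k$. By (\ref{defM}), there is a periodic function $(v_u,v_y,v_z)$, vanishing at $\theta=0$, such that
\begin{align*}
\omega\d_\theta v_u&=v_y-\dot\su,\\
\omega\d_\theta v_y-k\cdot\d_\theta v_z&=-V''(\su)v_u-\omega\dot\su_\theta-\dot\omega\su_\theta,\\
\omega\d_\theta v_z-k\,\d_\theta v_y&=-k\dot\su_\theta-\dot{\bar z}.
\end{align*}
The mean of the last equation gives $\dot{\bar z}=0$. Eliminating $v_y$ and $v_z$, we find
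\begin{equation}\label{hill}
\nu^2\d_\theta^2v_u+V''(\su)v_u=-2\omega\dot\su_\theta-\dot\omega\su_\theta.
\end{equation}

If $\alpha=0$, then $\su=0$, $V''(0)=\nu^2$ and $\dot\su=\dot a_1\cos\theta+\nu^{-1}\dot a_2\sin\theta$. The forcing in (\ref{hill}) is resonant, so that $\dot a=0$.

If $\alpha\ne0$, we multiply (\ref{hill}) by the homogeneous solution $\su_\theta$ and take the mean. This gives $\d_E(\omega W)\dot E=0$. Since $\dot E=V'(\alpha)\dot a_1$, we get $\dot a_1=\dot\nu=\dot\omega=0$. Then $\dot\su$ and $\su_\theta$ both solve the homogeneous equation and vanish at $0$, so that $\dot\su=\gamma\su_\theta$ for some constant $\gamma$. Moreover $v_u$ and $\d_\theta v_u$ vanish at $0$. The solution of (\ref{hill}) with these data is
$$v_u=-\gamma\,\omega\nu^{-2}\,\theta\,\su_\theta.$$
It is periodic only if $\gamma=0$. Hence $\dot w=0$. \qed

\medskip
{\bf Proof of Theorem \ref{trains}.}
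Take $w_0=(a_0,0)$ with $a_0=(\alpha_0,0)$. By Lemma \ref{KGadm}, the family is admissible near the closure of the range of $(\nabla S_0,w_0)$.

To obtain solutions of (\ref{KG}) we must impose $z=\e\nabla u$. We let $w_1$ and $\cL v$ have only $\bar z$-components, equal respectively to
$$\nabla\moy{\su(a_0,\cdot)}\qquad\hbox{and}\qquad\big(\e\nabla\moy{v_u}-\moy{v_z}\big)\big|_{t=0}.$$
The operator $\cL$ is bounded uniformly in $T$, by Lemma \ref{algebra}. Proposition \ref{formal} gives a formal solution $(u,y,z)$, and our choice ensures that $\moy z=\e\nabla\moy u$ at $t=0$.

Set $\mathcal C_j=z_j-D_ju$. Since $D_tu=y$ and $D_tz_j=D_jy$, we have $D_t\mathcal C_j=0$. Taking the mean gives $\d_t\moy{\mathcal C_j}=0$, so that $\moy{\mathcal C_j}=0$ for all times. If $\mathcal C_j$ were nonzero, its first nonzero coefficient in $\e$ would be annihilated by $\omega^{(0)}\d_\theta$ and have zero mean, which is impossible. Thus $z_j=D_ju$, and
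$$D_t^2u-\sum_jD_j^2u+V'(u)=0.$$
We multiply by $\d_\theta u$ and take the mean. Because $\d_\theta$ commutes with $D_t$ and $D_j$, we obtain
$$\d_t\moy{\d_\theta u\,D_tu}=\sum_j\d_j\moy{\d_\theta u\,D_ju}.$$
The term of order zero is the second equation of (\ref{whKG}). The first equation is contained in (\ref{modul}).

The proof of Lemma \ref{residual} applies equally to the formal identity $z_j-D_ju=0$. It shows that $z^{\rm app}-\e\nabla u^{\rm app}$ is $O(e^{-c/\e})$, together with its derivatives $(\e\d_x)^\alpha$ for $|\alpha|\le s$. We may therefore apply Proposition \ref{exact} to the data $(u^{\rm app},y^{\rm app},\e\nabla u^{\rm app})|_{t=0}$. The corresponding solution of (\ref{KG1}) satisfies $z=\e\nabla u$, so its first component solves (\ref{KG}). The estimate of Theorem \ref{trains} is the first component of (\ref{approx}). \qed

\end{document}
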